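\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tri}{\triangleright}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Reductive groups and the irreducibility problem]{Reductive groups and the irreducibility problem in type $A$ rings of representations}
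\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the parabolic induction of arbitrary irreducible representations of $p$-adic general linear groups, whenever the intertwining operators between the factors are invertible. Such a product is semisimple, and it decomposes exactly as a tensor product of irreducible representations of a connected reductive group.

This gives an irreducibility criterion in which neither factor is assumed to be $\square$-irreducible. The only obstruction, beyond a non-invertible intertwining operator, is a pair of prime factors attached to the same simple algebraic group. Leclerc's imaginary representation is the case of $SL_2$.

The method extracts tensor factors of modules over quantum affine algebras out of the coefficients of an endomorphism, and then applies Tannaka duality.
\end{abstract}

\maketitle

\section{Introduction}

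Let $F$ be a $p$-adic field, and let $\irr$ be the set of irreducible smooth complex representations of the groups $GL_n(F)$, $n\geq0$. Two questions on the parabolic induction $\pi\times\sigma$ of $\pi,\sigma\in\irr$ go back to Zelevinsky \cite{Zel}: when is it irreducible, and how does it decompose otherwise?

Gurevich \cite{Gur} answered both by a combinatorial rule, for a pair of ladder representations. The general theory developed since then assumes that one factor is \emph{$\square$-irreducible}, meaning that its square is irreducible. In that case $\pi\times\sigma$ is irreducible precisely when the intertwining operator $\pi\times\sigma\to\sigma\times\pi$ is invertible \cite{KKKO,LM18}. An example of Leclerc \cite{Lec} shows that this fails in general, and Lapid and M\'inguez \cite[\S1.3]{LM20} leave the general case without a conjectural criterion.

We remove the assumption. Our results determine when invertibility of the intertwining operator suffices for irreducibility, and what the product looks like when it does not.

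\subsection{Main result and examples}

We say that $\pi,\sigma\in\irr$ \emph{commute} if the leading Laurent coefficient at $s=0$ of the standard intertwining operator $\pi\nu^s\times\sigma\to\sigma\times\pi\nu^s$ is invertible. Here $\nu=|\det|_F$. This is a necessary condition for irreducibility of $\pi\times\sigma$. A representation need not commute with itself. We call $\pi\in\irr$ \emph{prime} if it has positive degree and is not a product of two representations of positive degree.

The first theorem treats representations that do commute with themselves.

\begin{theorem}\label{thm-group}
Suppose that $\tau_1,\ldots,\tau_k\in\irr$ commute with each other and with themselves. Then there are a connected complex reductive group $G$ and irreducible representations $E_1,\ldots,E_k$ of $G$ such that, for all $a_1,\ldots,a_k\geq0$, the product $\tau_1^{\times a_1}\times\cdots\times\tau_k^{\times a_k}$ is semisimple and
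\[
\End\left(\tau_1^{\times a_1}\times\cdots\times\tau_k^{\times a_k}\right)\cong\End_G\left(E_1^{\otimes a_1}\otimes\cdots\otimes E_k^{\otimes a_k}\right).
\]
These isomorphisms come from a fully faithful symmetric monoidal functor.
\end{theorem}

Our main result says that there is no other source of reducibility.

\begin{theorem}\label{thm-main}
Let $\pi_1,\ldots,\pi_k\in\irr$ be such that $\pi_i$ commutes with $\pi_j$ for $i\neq j$. There are factorizations $\pi_i\cong\tau_i\times\pi_i^\circ$ with the following properties.
\begin{enumerate}
\item The $\tau_i$ commute with each other and with themselves. Any irreducible representation that commutes with all $\tau_j$, $j\neq i$, also commutes with $\tau_i$.
\item Let $G,E_i$ be given by Theorem \ref{thm-group}, and let $E_1\otimes\cdots\otimes E_k=\bigoplus_\lambda E(\lambda)^{\oplus c_\lambda}$ be the decomposition into irreducibles. Let $\tau(\lambda)$ be the summand of $\tau_1\times\cdots\times\tau_k$ that corresponds to $E(\lambda)$. Then
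\[
\pi_1\times\cdots\times\pi_k\;\cong\;\bigoplus_\lambda\left(\tau(\lambda)\times\pi_1^\circ\times\cdots\times\pi_k^\circ\right)^{\oplus c_\lambda},
\]
and the representations in parentheses are irreducible and pairwise non-isomorphic.
\end{enumerate}
\end{theorem}

We deduce the following criterion. Recall that $\irr$ is parameterized by multisegments \cite{Zel}.

\begin{theorem}\label{thm-crit}
Let $\pi,\sigma\in\irr$ commute, and write each of them as a product of primes. Let $\tau_1,\ldots,\tau_k$ be those primes in the two lists that commute with themselves, and let $G,E_i$ be given by Theorem \ref{thm-group}.
\begin{enumerate}
\item Either $\tau_i$ is $\square$-irreducible and $\dim E_i=1$, or exactly one simple factor of the Lie algebra of $G$ acts non-trivially on $E_i$. In the second case we say that this factor \emph{carries} $\tau_i$.
\item The product $\pi\times\sigma$ is irreducible if and only if no simple factor carries both a prime of $\pi$ and a prime of $\sigma$.
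\item In particular, $\pi\times\sigma$ is irreducible in each of the following cases.
\begin{enumerate}
\item Every prime of $\pi$ is either $\square$-irreducible or does not commute with itself.
\item The multisegments of $\pi$ and $\sigma$ have no begin point in common, or no end point in common.
\end{enumerate}
\end{enumerate}
\end{theorem}

Commutation has a geometric sufficient condition. Let $C,D$ be the components of Lusztig's nilpotent variety attached to $\pi,\sigma$. If $\Ext^1(x,y)=0$ over the preprojective algebra, for a generic pair $(x,y)\in C\times D$, then $\pi$ and $\sigma$ commute \cite[Theorem 2.2]{Dro}. Hence we obtain the following.

\begin{corollary}\label{cor-geom}
If the generic $\Ext^1$ between $C$ and $D$ vanishes, then $\pi\times\sigma$ decomposes as in Theorem \ref{thm-main}. It is irreducible in the cases of Theorem \ref{thm-crit}(3).
\end{corollary}

In those cases, this is the ``if'' direction of the irreducibility conjecture in \cite[\S1.2]{LM20}, with its $\square$-irreducibility hypothesis dropped.

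For example, take Leclerc's representation $\pi=Z(\m)$, and set
\begin{gather*}
\m=[1,2]+[-1,1]+[0,0]+[-2,-1],\\
\m'=[1,2]+[0,1]+[-1,0]+[-2,-1]+[-1,2]+[-2,1].
\end{gather*}
It is known that $\pi\times\pi=Z(2\m)\oplus Z(\m')$. We will see in Section \ref{sec-proof} that the group attached to $\pi$ has derived group $SL_2$, and that for all $n$,
\begin{equation}\label{eq-lec}
\pi^{\times n}\cong\bigoplus_{0\leq j\leq n/2}Z\big((n-2j)\m+j\m'\big)^{\oplus\left(\binom nj-\binom n{j-1}\right)}.
\end{equation}
Thus $\dim\End(\pi^{\times n})$ is the $n$-th Catalan number.

We do not give a rule that reads $G$ off the multisegments. Nor do we decompose products whose factors fail to commute; those are always reducible.

\subsection{Quantum methods}

Quantum affine Schur--Weyl duality turns parabolic induction into a tensor product of modules over a Hopf algebra $U$. An endomorphism of $M\otimes D$ can then be written as $\sum a_r\otimes b_r$, and the $b_r$ generate a subalgebra of $\End_\C(D)$ that is stable under the adjoint action.

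We prove that, for simple $D$, every such subalgebra is the full matrix algebra of a tensor factor of $D$. Naturality of $R$-matrices then forces this factor to commute with everything that commutes with $M$. This part of the argument (Theorem \ref{thm-red}) holds for all untwisted quantum affine algebras.

The factors so obtained generate a symmetric monoidal category, which has no duals. We show that a sign attached to each multisegment is constant on the constituents of a commuting product. It follows that high exterior powers vanish. Inverting the top exterior power produces duals, and Deligne's theorem gives $G$.

\subsection{Relation to earlier work}

The closest earlier results all have a $\square$-irreducible factor. They are the theorem of Kang--Kashiwara--Kim--Oh \cite{KKKO}, its $p$-adic version \cite{LM18}, and the recent socle formulas of Lapid--M\'inguez \cite{LM26} and Droschl \cite{Dro}. We use a theorem from \cite{Dro} for the parity statement in Section \ref{sec-sign}.

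Theorem \ref{thm-main} may be compared with the theory of $R$-groups for induction from discrete series \cite{Sil}, and Theorem \ref{thm-group} with imaginary Schur--Weyl duality for affine KLR algebras \cite{KM}. They also recover, in our setting, Hernandez's theorem \cite{Her} that irreducibility of a product can be tested on pairs.

Several devices are borrowed. The trace argument in Lemma \ref{lem-simple} adapts Linchenko's argument for involutory Hopf algebras \cite{Lin}. Lemma \ref{lem-inv} uses the argument of \cite{KKKO}. The construction of duals from a determinant follows Doplicher--Roberts \cite{DR}.

\subsection{Outline}

Sections \ref{sec-prel} and \ref{sec-back} fix notation and state the known results that we use. Section \ref{sec-factors} constructs the factors $\tau_i$. Section \ref{sec-sign} studies the sign invariant, and Section \ref{sec-group} proves Theorem \ref{thm-group}. The remaining statements are proved in Section \ref{sec-proof}.

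\section{Preliminaries}\label{sec-prel}

\subsection{Multisegments}

Products of irreducible representations on distinct supercuspidal lines are irreducible, and the Hecke algebra isomorphisms of \cite{BK} reduce each line to that of the trivial character. So from now on all representations have finite length and supercuspidal support in $\{\nu^a:a\in\mathbb Z\}$. A representation of $GL_n(F)$ has \emph{degree} $n$.

We write $Z(\m)$ for the irreducible representation attached to a multisegment $\m$ by Zelevinsky's classification. The Grothendieck ring $\mathcal R$ is a polynomial ring. Fix a total order on multisegments that is compatible with addition and refines Zelevinsky's order. Then
\begin{equation}\label{eq-lead}
[Z(\m)][Z(\n)]=[Z(\m+\n)]+\text{lower terms}.
\end{equation}

We need two standard facts. The first comes from Gelfand--Kazhdan duality \cite{MW}, and the second is \cite[Lemma 3.10]{KKKO}, in the version of \cite[\S2]{LM18}.
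\begin{enumerate}
\item[(P1)] For irreducible $\sigma,\pi_i$, the representation $\sigma$ embeds in $\pi_1\times\cdots\times\pi_k$ if and only if it is a quotient of $\pi_k\times\cdots\times\pi_1$.
\item[(P2)] If $X\subseteq M_1\times M_2$ and $Y\subseteq M_2\times M_3$ satisfy $X\times M_3\subseteq M_1\times Y$, then there is $M'\subseteq M_2$ with $X\subseteq M_1\times M'$ and $M'\times M_3\subseteq Y$.
\end{enumerate}

\subsection{Intertwining operators}

The normalized intertwiners of the affine Hecke algebra \cite{Lus89} give meromorphic operators
\[
\R_{M,N}(s):M\nu^s\times N\to N\times M\nu^s.
\]
They are functorial in $M$ and $N$, satisfy the hexagon identities, and obey $\R_{N,M}(-s)\R_{M,N}(s)=1$. For irreducible $M,N$, the operator $\R_{M,N}$ is a scalar function times the standard one. Thus $M$ and $N$ commute if and only if some scalar multiple of $\R_{M,N}$ is holomorphic and invertible at $s=0$. This is a symmetric relation.

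\section{Background}\label{sec-back}

\subsection{Quantum affine algebras}

Let $U$ be an untwisted quantum affine algebra over $\C$, without derivation, with parameter $q$ real $>1$ or transcendental. Its generators $e_i,f_i,K_i^{\pm1}$ satisfy
\[
\Delta e_i=e_i\otimes1+K_i\otimes e_i,\qquad \Delta f_i=f_i\otimes K_i^{-1}+1\otimes f_i,\qquad\Delta K_i=K_i\otimes K_i.
\]
Let $U_i\cong U_{q_i}(\mathfrak{sl}_2)$ be the Hopf subalgebra attached to the node $i$ of the affine diagram. Modules are finite-dimensional and of type 1. They are graded by the classical weight lattice, in which the roots $\alpha_i$ are non-zero and distinct.

Write $N_z$ for the spectral shift of $N$. The universal $R$-matrix gives isomorphisms $N_z\otimes M\to M\otimes N_z$ over a field of Laurent series, which are functorial and satisfy the hexagon identities. For simple $M,N$ this isomorphism is a scalar multiple of a rational one, $R_{N,M}(z)$; see \cite[\S2]{KKKO}. We say that $N$ and $M$ \emph{commute} if a scalar multiple of $R_{N,M}(z)$ is regular and invertible at $z=1$.

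\begin{lemma}\label{lem-factor}
Suppose that $M\otimes M'$ is simple. Then $M$ commutes with $M'$, and a simple module $N$ that commutes with $M\otimes M'$ commutes with both $M$ and $M'$.
\end{lemma}

\begin{proof}
The leading coefficient of $R_{M,M'}$ is a non-zero map from a simple module to a module of the same dimension, so it is invertible.

Let $r,r'$ be the leading coefficients of $R_{N,M},R_{N,M'}$. Since $N$ is simple, $(1\otimes r')(r\otimes1)\neq0$ by \cite[Corollary 3.11]{KKKO}. So this composition is the leading coefficient of $R_{N,M\otimes M'}$, up to a scalar. It is invertible, and hence so are $r$ and $r'$.
\end{proof}

\subsection{Schur--Weyl duality}\label{sec-sw}

Let $q^2$ be the size of the residue field of $F$. For each $d\geq2$, Chari and Pressley \cite{CP} give an exact monoidal functor $\F_d$ to modules over $U=U_q'(\widehat{\mathfrak{sl}}_d)$. It takes $\R$ to a scalar multiple of the $R$-matrix. We normalize it so that a segment of length $i<d$ goes to an $i$-th fundamental module.

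In degrees less than $d$, the functor is fully faithful, and it takes $Z(\m)$ to the simple module whose Drinfeld polynomial is the product of those of the segments of $\m$. In any degree, $\F_d(Z(\m))\neq0$ if all segments of $\m$ have length less than $d$; see \cite{Rog} and \cite[\S7]{CP}.

Drinfeld polynomials multiply in a simple tensor product. So, for large $d$, every tensor factorization of $\F_d(Z(\m))$ comes from a factorization $Z(\m)\cong Z(\m')\times Z(\m'')$ with $\m=\m'+\m''$. For large $d$, two given irreducible representations commute if and only if their images do.

Let $f_{\m,\n}(s)$ be the scalar by which $\R_{Z(\m),Z(\n)}(s)$ acts on the tensor product of the highest weight vectors, for large $d$. The hexagon identities show that $f$ is multiplicative in each of $\m,\n$. We extend it to the free abelian group on segments. We have
\begin{equation}\label{eq-unit}
f_{\m,\n}(s)f_{\n,\m}(-s)=1.
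\end{equation}

For $a\leq b$, put
\[
\varepsilon=\varepsilon_{a,b}=[a,b]+[a+1,b+1]-[a,b+1]-[a+1,b],
\]
where $[a+1,a]=0$. This is a simple root monomial $A_{i,c}$ in the language of $q$-characters. The formula for the diagonal entries of the $R$-matrix (\cite[\S4.3]{FR}, \cite{FM}) reads as follows. For a segment $\Delta$, we have $f_{\varepsilon,\Delta}=1$ unless $\Delta=[a+j,b+j]$ for an integer $j$, and then
\begin{equation}\label{eq-FR}
f_{\varepsilon,\Delta}(s)=\left(\frac{q^{s-j}-q^{j-s}}{q^{s-j+1}-q^{j-s-1}}\right)^{\pm1}.
\end{equation}
Conventions affect only the overall exponent, the sign of $s$, and a constant power of $q$. None of these will matter.

\subsection{Hyperbolic restriction}\label{sec-hyp}

View $\m$ as a representation of the equioriented quiver of type $A$. Let $O_\m$ be its orbit and $IC_\m$ the corresponding simple perverse sheaf. Let $\mathrm{Res}$ be Lusztig's restriction functor, without a shift. We use the following consequence of \cite[Theorem 2.1]{Dro}.

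\begin{proposition}\label{prop-dro}
If $Z(\m)$ and $Z(\n)$ commute, there is an integer $j$ such that, for every constituent $Z(\kk)$ of their product, $(IC_\m\boxtimes IC_\n)[-j]$ is a direct summand of $\mathrm{Res}\,IC_\kk$.
\end{proposition}

Indeed, that theorem identifies the multiplicities in the image of the leading intertwiner with those in a single perverse degree of the semisimple complexes $\mathrm{Res}\,IC_\kk$.

\section{Tensor factors}\label{sec-factors}

\subsection{Stable subalgebras}

For a $U$-module $D$, let $U$ act on $\End_\C(D)$ by $h\tri b=h_{(1)}b\,S(h_{(2)})$. Explicitly,
\[
K_i\tri b=K_ibK_i^{-1},\qquad e_i\tri b=e_ib-K_ibK_i^{-1}e_i,\qquad f_i\tri b=(f_ib-bf_i)K_i.
\]
A unital subalgebra preserved by this action will be called \emph{stable}. A stable subalgebra is graded by weights.

\begin{lemma}\label{lem-simple}
If $D$ is simple, every stable subalgebra $\B\subseteq\End_\C(D)$ is a simple algebra.
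\end{lemma}

\begin{proof}
Let $J$ be the radical of $\B$. Fix $i$ and write $K=K_i$. The functional $t(b)=\tr(K^{-1}b)$ is $U_i$-invariant, and $t(b'b)=t(b\,K^{-1}b'K)$. Hence
\[
J_i=\{b\in\B:\ t(bb')=0\text{ for all }b'\in\B\}
\]
is a two-sided ideal that is preserved by $U_i$. We claim that $J_i=J$.

Since $K$ normalizes $J$, for $b\in J$ the operator $K^{-1}b$ maps $J^nD$ into $J^{n+1}D$. It is nilpotent, so $J\subseteq J_i$.

Suppose that $J_i\neq J$. The unit of the algebra $J_i/J$ is fixed by $K$. As $K$ acts semisimply, this unit lifts to a fixed element of $J_i$. A suitable polynomial in the lift is a non-zero idempotent $p\in J_i$ that commutes with $K$. Then $t(p)=\tr(K^{-1}|_{pD})$ is a non-empty sum of powers of $q$, so it is non-zero. This contradiction proves the claim.

Thus $J$ is preserved by every $U_i$, and therefore by $U$. It follows that $JD$ is a proper submodule of $D$, and so $J=0$.

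Each $K_i$ permutes the central idempotents of $\B$. Its eigenvalues on $\B$ are powers of $q$, so it fixes them. Let $p$ be one of them. The twisted Leibniz rule gives $e_i\tri p=2p(e_i\tri p)$, whence $e_i\tri p=0$. Similarly $f_i\tri p=0$. So $p$ commutes with $U$ and is a scalar.
\end{proof}

\begin{proposition}\label{prop-div}
Let $D$ be simple and let $\B\subseteq\End_\C(D)$ be stable. Then there is an isomorphism of $U$-modules $D\cong V\otimes D^\circ$ under which $\B=\End_\C(V)\otimes1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-simple} there is such a decomposition of vector spaces. The weight grading on the matrix algebra $\B$ comes from a grading on $V$, so we may assume that the decomposition is graded. Then $K_i=K_i'\otimes K_i''$. The factors are determined by the gradings up to a rescaling $(K_i',K_i'')\mapsto(\lambda K_i',\lambda^{-1}K_i'')$.

The maps $b\mapsto K_i'^{-1}(e_i\tri b)$ and $b\mapsto(f_i\tri b)K_i'^{-1}$ are derivations of $\End_\C(V)$, of weights $\alpha_i$ and $-\alpha_i$. They are inner. Subtracting the corresponding operators from $e_i$ and $f_i$, and using that the commutant of $\B$ is $1\otimes\End_\C(D^\circ)$, we obtain
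\begin{equation}\label{eq-split}
e_i=e_i'\otimes1+K_i'\otimes e_i'',\qquad f_i=f_i'\otimes K_i''^{-1}+1\otimes f_i''.
\end{equation}
Here $e_i',e_i''$ have weight $\alpha_i$, and $f_i',f_i''$ have weight $-\alpha_i$. It remains to verify the relations of $U$ on each factor.

Put
\[
X'_{ij}=[e_i',f_j']-\delta_{ij}\frac{K_i'-K_i'^{-1}}{q_i-q_i^{-1}},
\]
and define $X''_{ij}$ in the same way. By \eqref{eq-split}, the relation for $[e_i,f_j]$ on $D$ becomes
\[
X_{ij}'\otimes K_j''^{-1}+K_i'\otimes X_{ij}''=0.
\]
So $X'_{ij}=c_{ij}K_i'$ and $X''_{ij}=-c_{ij}K_j''^{-1}$ for scalars $c_{ij}$. For $i\neq j$, comparing weights gives $c_{ij}=0$. For $i=j$ we get
\[
[e_i',f_i']=\frac{\kappa K_i'-K_i'^{-1}}{q_i-q_i^{-1}}
\]
for a scalar $\kappa$. Since $\tr K_i'^{-1}\neq0$, taking traces shows that $\kappa\neq0$. Rescale $K_i'$ by $\lambda$ with $\lambda^2=\kappa$. In \eqref{eq-split} this divides $e_i''$ and $f_i'$ by $\lambda$, and it achieves $c_{ii}=0$.

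Now $V$ and $D^\circ$ are $U_i$-modules for each $i$. The ratios of the eigenvalues of $K_i'$ are powers of $q$. Hence a choice of the sign of $\lambda$ makes both modules of type 1.

Finally, let $i\neq j$. In the finite-dimensional $U_i$-module $\End_\C(V)$, the vector $e_j'$ is killed by $f_i$ and has weight equal to the Cartan integer $a_{ij}$. It is therefore killed by $e_i^{1-a_{ij}}$, and this is the quantum Serre relation. The remaining Serre relations follow in the same way.
\end{proof}

\subsection{Coefficients of endomorphisms}

Let $M$ be a module and $D$ a simple module. Write $e\in\End_U(M\otimes D)$ as $\sum a_r\otimes b_r$, with linearly independent $a_r$. We call the $b_r$ the \emph{coefficients} of $e$. From $\Delta(h)e=e\Delta(h)$ we get
\begin{equation}\label{eq-coef}
\sum a_r\otimes(h\tri b_r)=\sum S(h_{(1)})a_rh_{(2)}\otimes b_r.
\end{equation}
So the coefficients of any set of endomorphisms generate a stable subalgebra.

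\begin{proposition}\label{prop-coef}
Let $M=M_1\otimes\cdots\otimes M_l$ with $M_j$ simple. Let $D=V\otimes D^\circ$ be the factorization attached to the algebra generated by all coefficients of $\End_U(M\otimes D)$.
\begin{enumerate}
\item The map $\End_U(M\otimes V)\to\End_U(M\otimes D)$ is bijective.
\item A simple module $N$ that commutes with all $M_j$ commutes with $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
By construction, every endomorphism has the form $e'\otimes1_{D^\circ}$. The identity $h\otimes1=\Delta(h_{(1)})(1\otimes S(h_{(2)}))$ shows that $e'$ commutes with $U$. This proves (1).

Let $\mathcal O$ be the local ring of $\C(z)$ at $z=1$. Let $R_{N,M}$ be the product of the $R_{N,M_j}$, scaled to be invertible over $\mathcal O$. By functoriality, each $e\in\End_U(M\otimes D)$ satisfies, on $M\otimes N_z\otimes D$,
\[
(1\otimes R_{N,D})^{-1}(e\otimes1)(1\otimes R_{N,D})=(R_{N,M}\otimes1)(1\otimes e)(R_{N,M}\otimes1)^{-1}.
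\]
The right side is regular at $z=1$. Hence $R_{N,D}^{-1}(b\otimes1)R_{N,D}$ is regular for every coefficient $b$, and so for every $b\in\End_\C(V)$. Up to a scalar, $R_{N,D}=(1\otimes R_{N,D^\circ})(R_{N,V}\otimes1)$, and the first factor commutes with $b$. Therefore $R_{N,V}^{-1}(b\otimes1)R_{N,V}$ is regular.

Consider the $\mathcal O$-lattice
\[
L=R_{N,V}\big((N_z\otimes V)_{\mathcal O}\big)\subseteq(V\otimes N_z)_{\C(z)}.
\]
We have just seen that it is preserved by $\End_\C(V)\otimes1$, so $L=V\otimes L_0$ for a lattice $L_0$. It is also preserved by $U$. The identity $1\otimes h=(S(h_{(1)})\otimes1)\Delta(h_{(2)})$ then shows that $L_0$ is preserved by $U$. As $N$ is simple, Nakayama's lemma gives $L_0=(z-1)^n(N_z)_{\mathcal O}$ for some $n$. Thus $(z-1)^{-n}R_{N,V}$ is invertible over $\mathcal O$.
\end{proof}

\begin{theorem}\label{thm-red}
Let $M_1,\ldots,M_k$ be simple $U$-modules, with $M_i$ commuting with $M_j$ for $i\neq j$. There are factorizations $M_i\cong V_i\otimes M_i^\circ$ such that, with $W=\bigotimes V_i$ and $W^\circ=\bigotimes M_i^\circ$, the following hold.
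\begin{enumerate}
\item We have $\bigotimes M_i\cong W\otimes W^\circ$, and $\End_U(W)\to\End_U(W\otimes W^\circ)$ is bijective.
\item A simple module that commutes with all $V_j$, $j\neq i$, commutes with $V_i$. In particular, $V_i$ commutes with itself.
\end{enumerate}
The same statement holds for $\irr$ and parabolic induction.
\end{theorem}

\begin{proof}
By Lemma \ref{lem-factor}, factors of different $M_i$ commute, so they may be reordered freely. The choice $V_i=M_i$ satisfies (1). Among all choices that satisfy (1), take one with $\sum\dim V_i$ minimal.

Move $V_i$ to the last position in $W$, and apply Proposition \ref{prop-coef} with $D=V_i$. By part (1) of that proposition and minimality, the resulting factor is all of $V_i$. Part (2) then gives the assertion. We may take $V_i$ itself as the test module, since it commutes with the other $V_j$.

For $\irr$, minimize the sum of the degrees instead. Given a test representation, run the same argument through $\F_d$ with $d$ large, as in Section \ref{sec-sw}.
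\end{proof}

\section{A sign invariant}\label{sec-sign}

By \eqref{eq-unit}, the function $f_{\m,\m}$ is regular at $0$, and
\[
\chi(\m):=f_{\m,\m}(0)\in\{\pm1\}.
\]
Writing $\ord$ for the order at $s=0$, the same identity gives
\begin{equation}\label{eq-quad}
\chi(\m+\n)=\chi(\m)\,\chi(\n)\,(-1)^{\ord f_{\m,\n}}.
\end{equation}

\begin{lemma}\label{lem-sign}
The sign $\chi(\m)(-1)^{\dim O_\m}$ depends only on the dimension vector of $\m$.
\end{lemma}

\begin{proof}
Let $\langle\m,\n\rangle$ be the dimension of the space of quiver homomorphisms from $\m$ to $\n$, extended bilinearly. The sum $\dim O_\m+\langle\m,\m\rangle$ depends only on the dimension vector. The elements $\varepsilon_{a,b}$ generate the group of virtual multisegments of dimension vector zero. So it is enough to show that $\chi(\m)(-1)^{\langle\m,\m\rangle}$ is unchanged when $\varepsilon=\varepsilon_{a,b}$ is added to $\m$.

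Let $u$ be the sum of the multiplicities of $[a,b]$ and $[a+1,b+1]$ in $\m$. By \eqref{eq-FR}, $\ord f_{\varepsilon,\m}\equiv u\pmod2$. The same formula shows that $f_{\varepsilon,\varepsilon}(0)$ is minus a power of $q$, so $\chi(\varepsilon)=-1$. By \eqref{eq-quad},
\[
\chi(\m+\varepsilon)=(-1)^{u+1}\chi(\m).
\]

On the other hand, $\varepsilon$ is the alternating sum of the terms of an almost split sequence whose end terms are $[a,b]$ and $[a+1,b+1]$. Hence $\langle\m,\varepsilon\rangle+\langle\varepsilon,\m\rangle=u$ and $\langle\varepsilon,\varepsilon\rangle=1$. So $\langle\m,\m\rangle$ changes by $u+1$ as well.
\end{proof}

\begin{proposition}\label{prop-sign}
If $Z(\m)$ and $Z(\n)$ commute, then $\chi(\kk)=\chi(\m+\n)$ for every constituent $Z(\kk)$ of $Z(\m)\times Z(\n)$.
\end{proposition}

\begin{proof}
Lusztig's direct images of constant sheaves from varieties of flags have cohomology sheaves only in even degrees \cite[\S10]{Lus90}. Hence $IC_\kk[-\dim O_\kk]$ is a summand of an even shift of one of them. The functor $\mathrm{Res}$ takes such a direct image to a sum of even shifts of external products of such direct images \cite[\S9.2]{Lus93}.

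So the cohomology sheaves of $\mathrm{Res}\,IC_\kk$ lie in degrees congruent to $\dim O_\kk$ modulo $2$. Proposition \ref{prop-dro} now gives
\[
\dim O_\kk\equiv j+\dim O_\m+\dim O_\n\pmod2,
\]
with $j$ independent of $\kk$. Since $Z(\m+\n)$ is one of the constituents, Lemma \ref{lem-sign} completes the proof.
\end{proof}

\section{The case of self-commuting factors}\label{sec-group}

Let $\tau_i=Z(\m_i)$, $1\leq i\leq k$, be as in Theorem \ref{thm-group}. For $a\in\mathbb N^k$, put
\[
\tau^a=\tau_1^{\times a_1}\times\cdots\times\tau_k^{\times a_k},\qquad\m(a)=\sum a_i\m_i.
\]

\subsection{A symmetric category}

Let $\T_a$ be the category of subquotients of finite direct sums of copies of $\tau^a$. Let $\T=\bigoplus_a\T_a$, with no morphisms between different components. This is an abelian monoidal category with an exact product. Its Grothendieck ring embeds in $\mathcal R[t_1,\ldots,t_k]$, so it is a domain.

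For $M\in\T_a$ and $N\in\T_b$, the operator $\R_{M,N}(s)/f_{\m(a),\m(b)}(s)$ is holomorphic and invertible at $s=0$. This holds for pairs of generators by assumption, for their products by the hexagon identities, and for subquotients by functoriality. Let $c_{M,N}$ be its value at $0$. By \eqref{eq-unit}, $c$ is a symmetric braiding on $\T$. In particular, the Schur functors $S_\lambda$ are defined on $\T$.

\begin{lemma}\label{lem-even}
Let $X=Z(\kk)$ be a simple object of $\T_a$. Then the constituent $Z(n\kk)$ of $X^{\times n}$ lies in $\Sym^nX$.
\end{lemma}

\begin{proof}
We first show, by induction on $\sum a_i$, that $\chi(\kk)=\chi(\m(a))$. The object $X$ is a constituent of $Z(\n)\times\tau_i$, for some $i$ and some simple object $Z(\n)$ of a smaller component $\T_{a'}$. These two factors commute, so $\chi(\kk)=\chi(\n+\m_i)$ by Proposition \ref{prop-sign}.

The ratio $f_{\n,\m_i}/f_{\m(a'),\m_i}$ is the scalar by which an operator, holomorphic and invertible at $0$, acts on highest weight vectors. So its order is zero. By \eqref{eq-quad} and induction, $\chi(\n+\m_i)=\chi(\m(a')+\m_i)$, as required.

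Now $c_{X,X}$ acts on the constituent $Z(2\kk)$ by $\chi(\kk)/\chi(\m(a))=1$. Hence $Z(n\kk)$ occurs in $\Sym^2X\times X^{\times(n-2)}$. It has multiplicity one in $X^{\times n}$, so $S_n$ acts on it by a character, and this character is trivial.
\end{proof}

\subsection{Exterior powers}

For $M\in\T_a$, let $\psi^n(M)\in\mathcal R$ be the value of the $n$-th power sum under the ring homomorphism $s_\lambda\mapsto[S_\lambda M]$. This Adams operation is additive in exact sequences. Together with \eqref{eq-lead} and Lemma \ref{lem-even}, this gives
\begin{equation}\label{eq-adams}
[M]=\alpha[Z(\kk)]+\text{lower terms}\quad\Longrightarrow\quad\psi^n(M)=\alpha[Z(n\kk)]+\text{lower terms}.
\end{equation}

\begin{proposition}\label{prop-rank}
For each $\tau=\tau_i$, we have $\Lambda^n\tau=0$ for large $n$.
\end{proposition}

\begin{proof}
Choose $d$ larger than the number of points in the smallest interval that contains the support of $\tau$. Then $\F_d$ kills no constituent of $\tau^{\times n}$. So the length of $\tau^{\times n}$ is at most $(\dim\F_d\tau)^n$. The largest dimension of an irreducible representation of $S_n$ grows faster than any exponential. Hence $S_\lambda\tau=0$ for some $\lambda$, and then for all partitions that contain $\lambda$.

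By the Jacobi--Trudi identity and the Hankel determinant criterion, the generating series of the exterior powers is rational over $\mathbb K=\mathrm{Frac}\,\mathcal R$. Over an algebraic closure, write it in lowest terms as
\[
\sum_n[\Lambda^n\tau]\,t^n=\frac{\prod_{i=1}^r(1+x_it)}{\prod_{j=1}^l(1-y_jt)},\qquad x_i,y_j\neq0.
\]
We must show that $l=0$. Suppose that $l\geq1$.

Let $A=S_{(l^r)}\tau$ and $B=S_{(l^r,1)}\tau$. The classes $[S_\lambda\tau]$ are the hook Schur functions of $(x\,|\,y)$. Their factorization formula \cite{BR} gives
\[
[A]=\prod_{i,j}(x_i+y_j)\neq0,\qquad[B]=[A]\sum_jy_j,\qquad[S_{(l^{r+1})}\tau]=[A]\prod_jy_j\neq0.
\]
The last equation forces $B\neq0$. The class $\psi^n(S_\lambda\tau)$ is the same hook Schur function, evaluated at $x_i^n$ and $(-1)^{n-1}y_j^n$. Therefore
\begin{equation}\label{eq-ratio}
\frac{\psi^n(B)}{\psi^n(A)}=-\sum_j(-y_j)^n.
\end{equation}

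By \eqref{eq-lead}, leading terms define a valuation on $\mathbb K$ with residue field $\mathbb Q$. Let $\alpha[Z(\kk_A)]$ and $\beta[Z(\kk_B)]$ be the leading terms of $[A]$ and $[B]$. Put $u=[Z(\kk_B)]/[Z(\kk_A)]$ and $\gamma=\beta/\alpha>0$. By \eqref{eq-adams}, the quantity \eqref{eq-ratio} divided by $u^n$ lies in the valuation ring and has residue $\gamma$, for every $n$.

It follows that the polynomial
\[
\prod_j\left(1+\frac{y_jt}{u}\right)=\exp\left(\sum_{n\geq1}\frac{\psi^n(B)}{u^n\psi^n(A)}\,\frac{t^n}{n}\right)
\]
reduces to $(1-t)^{-\gamma}$. This is not a polynomial, a contradiction.
\end{proof}

\subsection{Duals}

Let $T_i=\Lambda^{d_i}\tau_i$ be the last non-zero exterior power, and let $T=T_1\times\cdots\times T_k$. By Pieri's rule, $T_i\times T_i=S_{(2^{d_i})}\tau_i$, and this lies in $\Sym^2T_i$. Hence $c_{T_i,T_i}=1$, and so $c_{T,T}=1$.

\begin{lemma}\label{lem-inv}
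The functor $M\mapsto M\times T$ on $\T$ is fully faithful, and it induces bijections on subobjects.
\end{lemma}

\begin{proof}
Let $Y\subseteq M\times T$ and $Y'=c_{M,T}(Y)$. Since $c_{T,T}=1$, we have $c_{M\times T,T}=c_{M,T}\times1$. By functoriality this map takes $Y\times T$ onto $T\times Y$. Thus $Y'\times T=T\times Y$.

By (P2), there is $M'\subseteq M$ with $Y'\subseteq T\times M'$ and $M'\times T\subseteq Y$. Comparing lengths gives $Y=M'\times T$. Applying this to the graph of a morphism proves fullness. Faithfulness is clear.
\end{proof}

We may therefore invert $T$. The result $\T[T^{-1}]$ is an abelian symmetric monoidal category with an exact product. It contains $\T$ as a full subcategory closed under subobjects, and its Grothendieck ring is a domain. Each $T_i$ is invertible in it.

\begin{lemma}\label{lem-dual}
Each $\tau_i$ has a dual in $\T[T^{-1}]$.
\end{lemma}

\begin{proof}
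Write $\tau=\tau_i$ and $d=d_i$, and consider the composition
\[
\tau\times T_i\longrightarrow\tau\times\Lambda^{d-1}\tau\times\tau\longrightarrow T_i\times\tau
\]
of the natural inclusion and projection. Since $\Lambda^{d+1}\tau=0$, only the representation $(2,1^{d-1})$ of $S_{d+1}$ contributes to the two ends.

In that representation, the antisymmetrizers $P,P'$ of the last and the first $d$ letters have rank one, and $PP'P=d^{-2}P$. So the composition is an isomorphism. After rescaling, it is one of the two zigzag identities for $\tau$ and $\Lambda^{d-1}\tau\times T_i^{-1}$. The other zigzag is then an idempotent, and its image is a dual of $\tau$.
\end{proof}

We record one more elementary fact.

\begin{lemma}\label{lem-ss}
Let $M$ be a product of pairwise commuting irreducible representations. If $\End(M)$ is a semisimple algebra, then $M$ is semisimple.
\end{lemma}

\begin{proof}
The product is isomorphic to the product in the reverse order. By (P1), each irreducible subrepresentation of $M$ is also a quotient of $M$.

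The endomorphisms with semisimple image form a two-sided ideal, which is generated by a central idempotent $p$. Suppose that $(1-p)M$ contains an irreducible $\sigma$. Then $\phi:M\twoheadrightarrow\sigma\hookrightarrow M$ belongs to the ideal, so $\phi=p\phi=0$, which is absurd. Hence $M=pM$ is semisimple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-group}]
Since the product is exact, kernels and cokernels of maps between objects with duals again have duals. So the $\tau_i$ and their duals generate, under sums, products, kernels and cokernels, a full rigid abelian subcategory $\mathcal G\subseteq\T[T^{-1}]$. By Proposition \ref{prop-rank}, every object of $\mathcal G$ has a vanishing exterior power.

By Deligne's theorem \cite[Th\'eor\`eme 7.1]{Del}, $\mathcal G$ is equivalent, as a symmetric monoidal category, to $\mathrm{Rep}\,G$ for a complex algebraic group $G$. Let $E_i$ correspond to $\tau_i$. The $E_i$ are irreducible and their sum is faithful, so $G$ is reductive.

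Let $A$ be the regular representation of the component group $\Gamma$ of $G$. Then $[A]^2=|\Gamma|\,[A]$. The Grothendieck ring of $\T[T^{-1}]$ is a domain, so $[A]=|\Gamma|\cdot1$ in it. Thus every irreducible summand of $A$ receives a non-zero map from the unit object. So $\Gamma$ is trivial and $G$ is connected.

The isomorphisms of endomorphism algebras follow from full faithfulness. These algebras are semisimple, so Lemma \ref{lem-ss} applies to each $\tau^a$. In particular, $\T$ is semisimple and is contained in $\mathcal G$.
\end{proof}

\section{The main problem}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Theorem \ref{thm-red} supplies factorizations that satisfy (1). It also gives an isomorphism
\[
\End(\tau_1\times\cdots\times\tau_k)\cong\End(\pi_1\times\cdots\times\pi_k),
\]
induced by multiplication with $\pi_1^\circ\times\cdots\times\pi_k^\circ$. By Theorem \ref{thm-group}, both algebras are isomorphic to $\End_G(E_1\otimes\cdots\otimes E_k)$. So $\pi_1\times\cdots\times\pi_k$ is semisimple by Lemma \ref{lem-ss}. Its irreducible summands are the images of primitive idempotents, which gives (2).
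\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-crit}]
By Lemma \ref{lem-factor}, the primes in the two lists commute pairwise.

(1) The representation $E_i\otimes E_i$ is irreducible if and only if $\dim E_i=1$. Suppose that two distinct simple factors $\g_1,\g_2$ act non-trivially on $E_i$. After a twist by a power of $T$, the $G$-modules $\g_1,\g_2$ correspond to simple objects $N_1,N_2$ of $\T$.

The split Casimir elements of $\g_1$ and $\g_2$ give non-scalar endomorphisms $\Omega_1$ of $N_1\times\tau_i$ and $\Omega_2$ of $\tau_i\times N_2$. They commute on $N_1\times\tau_i\times N_2$. Apply $\F_d$ with $d$ large, and put $D=\F_d\tau_i$. The coefficients of $\Omega_1$ and of $\Omega_2$ in $\End_\C(D)$ then commute with each other.

The coefficients of $\Omega_1$ are not all scalar, because $N_1$ is irreducible. Since $\tau_i$ is prime, \eqref{eq-coef} and Proposition \ref{prop-div} show that they generate $\End_\C(D)$. So the coefficients of $\Omega_2$ are scalar. As $N_2$ is irreducible, $\Omega_2$ is scalar, a contradiction.

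(2) Apply Theorem \ref{thm-red} to the list of all the primes. The factor that it extracts from a prime is either trivial or the prime itself, and in the second case the prime commutes with itself. So every endomorphism of $\pi\times\sigma$ is induced from $\tau_1\times\cdots\times\tau_k$, and
\[
\End(\pi\times\sigma)\cong\End_G(E_1\otimes\cdots\otimes E_k).
\]
By Lemma \ref{lem-ss}, $\pi\times\sigma$ is irreducible if and only if $E_1\otimes\cdots\otimes E_k$ is. For a connected reductive group, this happens exactly when no simple factor acts non-trivially on two of the $E_i$. Two primes of $\pi$ have an irreducible product, so they are not carried by the same factor. The same holds for $\sigma$, and (2) follows.

(3) Case (a) is immediate from (1) and (2).

For (b), suppose that $\pi\times\sigma$ is reducible. Let $\tau,\tau'$ be the factors of $\pi,\sigma$ given by Theorem \ref{thm-main}. Both have positive degree, and they commute with exactly the same irreducible representations.

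Let $\nu^b$ and $\nu^{b'}$ be the lowest points of their supports, and suppose that $b<b'$. Then $\nu^{b-1}\times\tau'$ is irreducible, so $\nu^{b-1}$ commutes with $\tau'$, and hence with $\tau$. But the standard intertwining operators between $\nu^{b-1}$ and $\tau$ are holomorphic and non-zero at $s=0$, because the supports are disjoint. Their composition vanishes there, because $\nu^b$ lies in the support of $\tau$ and $\nu^{b-2}$ does not. This is a contradiction.

By symmetry $b=b'$. The multisegments of $\tau$ and $\tau'$ are contained in those of $\pi$ and $\sigma$, so $b$ is a common begin point. The highest points of the supports give a common end point in the same way.
\end{proof}

It remains to verify \eqref{eq-lec}. For Leclerc's $\pi$, the generic $\Ext^1$ of its component with itself vanishes \cite[\S2]{LM21}. So $\pi$ commutes with itself, and Theorem \ref{thm-group} gives a pair $(G,E)$.

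By Lemma \ref{lem-even}, $Z(2\m)$ lies in $\Sym^2\pi$. Since $\pi$ is not $\square$-irreducible, $\dim E>1$, and hence $\Lambda^2\pi=Z(\m')$. This is an irreducible product of two ladder representations \cite[\S3.2]{LM20}, so it is $\square$-irreducible. Thus $\dim\Lambda^2E=1$, so $\dim E=2$ and $G\supseteq SL_2$.

The representation $\Sym^nE$ is then irreducible, and it corresponds to $Z(n\m)$ by Lemma \ref{lem-even}. Formula \eqref{eq-lec} is now the Clebsch--Gordan rule.

\end{document}
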